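\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{ques}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{remark}
\newtheorem{step}{Step}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Hdg}{Hdg}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
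\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title[Non-algebraic degree four classes on abelian varieties]{Abelian varieties with non-algebraic degree four Hodge classes of every prime order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{primary 14C25, 14C30, secondary 14K05}
\keywords{algebraic cycles, abelian varieties, integral Hodge conjecture}

\begin{abstract}
We show that the integral Hodge conjecture for codimension two cycles on abelian varieties fails at every prime. For each squarefree integer $n>1$, we construct a simple complex abelian variety with two divisor classes $L$ and $L'$ such that $L\cdot L'/n$ is an integral class of order exactly $n$ modulo algebraic classes. The proof rests on an obstruction that ties a cycle of codimension $2$ to the component of degree $2p+2$ of its Chern character, and on a theorem of Engel and Schreieder. As an application, the third unramified cohomology group of an abelian variety with $\Q/\Z$-coefficients need not be $p$-divisible, whatever the prime $p$.
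\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a complex abelian variety, and let $\Hdg^{2c}(A)\subset H^{2c}(A,\Z)$ be its group of integral Hodge classes of degree $2c$. The integral Hodge conjecture for cycles of codimension $c$ on $A$ is the vanishing of
\begin{equation}\label{eq:defect}
Z^{2c}(A):=\coker\bigl(\CH^c(A)\longrightarrow\Hdg^{2c}(A)\bigr).
\end{equation}
We say that the conjecture \emph{fails at a prime $p$} if this group has an element of order $p$.

For arbitrary smooth projective varieties, the conjecture fails in codimension two at every prime, by Atiyah--Hirzebruch \cite{AH} and Koll\'ar \cite{Trento}. Their constructions do not apply to abelian varieties, and the first results in this case were positive. The conjecture holds for abelian threefolds \cite{Grabowski}, and for one-cycles on products of Jacobians \cite{BdGF}.

The first counterexamples are due to Engel, de Gaay Fortman and Schreieder \cite{EdGFS}. They proved that on a very general principally polarized abelian variety $(B,\theta)$ of dimension $g\geq4$, no odd multiple of $\theta^c/c!$ is algebraic for $2\leq c\leq g-1$. Engel and Schreieder \cite{ES} then showed that on the same varieties the conjecture fails in codimension $c<g$ at all primes $p\leq(c+1)/2$. In this result the codimension grows with the prime. In codimension two, where $\theta^2$ is algebraic, only the prime $2$ can be seen. To our knowledge, no element of odd order $>1$ in $Z^4(A)$ has been found on any abelian variety, and the following question has remained open.

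\begin{ques}\label{ques:main}
Does the integral Hodge conjecture for codimension two cycles on abelian varieties hold after inverting $2$, or at least after inverting some fixed integer?
\end{ques}

A version of this question in dimension four appears in \cite[Problem 32]{Report}. It concerns fourfolds isogenous to a product of two very general abelian surfaces, with surfaces glued along their $p$-torsion, $p\geq5$, as a test case.

Our main theorem gives a negative answer to both parts of Question \ref{ques:main}.

\begin{theorem}\label{thm:main}
Let $n>1$ be a squarefree integer, and let $g$ be an integer with $g\geq2p$ for all primes $p\mid n$. There exist a complex abelian variety $A$ of Picard number two and classes $L,L'\in\NS(A)$ such that $L\cdot L'$ is divisible by $n$ in $H^4(A,\Z)$ and the Hodge class
$$\alpha:=\frac{L\cdot L'}{n}$$
has order exactly $n$ in $Z^4(A)$. Moreover, $Z^4(A)\otimes\Z_p\cong\Z/p$ for every odd prime $p\mid n$. One can choose $A$ of either of the following kinds:
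\begin{enumerate}[label=\textup{(\roman*)}]
\item\label{it:simple} $A$ is simple of dimension $2g+4$, and $\End(A)\otimes\Q$ is a real quadratic field;
\item\label{it:split} $A$ has dimension $g+4$ and is isogenous to a product of two independently very general polarized abelian varieties, of dimensions $2$ and $g+2$.
\end{enumerate}
\end{theorem}

In particular, the conjecture fails at $p$ in codimension two on some abelian variety of dimension $2p+4$. At least two divisor classes are needed for this: on a very general polarized abelian variety of any type, $Z^4$ has order at most two; see Proposition \ref{prop:rank_one}.

We prove Theorem \ref{thm:main} by specialization, a method that goes back to Koll\'ar \cite{Trento}. However, $\alpha$ becomes algebraic on our special fibre (Remark \ref{rem:special}), so it is not enough to specialize the class of a cycle. We specialize its structure sheaf instead, and use the whole Chern character. The higher components of the Chern character are integral Hodge classes on the very general fibre, and there are very few of these. The following geometric statement makes this precise.

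\begin{theorem}\label{thm:family}
Let $n$ and $g$ be as in Theorem \ref{thm:main}. Let $E$ be an elliptic curve, let $(B,\theta)$ be a principally polarized abelian variety of dimension $g$, and let $\pi\colon E\times B\to B$ be the projection. There exist a projective family of abelian varieties $\cA\to S$ over a contractible complex manifold, a point $0\in S$ and a homomorphism
$$\iota\colon E\times B\longrightarrow A_0$$
with the following properties. Here $A$ is a very general fibre, and its cohomology is identified with that of $A_0$ by parallel transport.
\begin{enumerate}
\item\label{it:fibre} The variety $A$ has Picard number two, and its rational Hodge classes are polynomials in divisor classes. It can be chosen of kind \ref{it:simple} or of kind \ref{it:split}.
\item\label{it:high} For every prime $p\mid n$ and every $\gamma\in\Hdg^{2p+2}(A)$, the class $\pi_*\iota^*\gamma$ is divisible by $p$ in $H^{2p}(B,\Z)$.
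\item\label{it:low} There are $L,L'\in\NS(A)$ such that $\alpha=L\cdot L'/n$ is integral and $\pi_*\iota^*\alpha\equiv\theta\pmod n$.
\end{enumerate}
\end{theorem}

When $B$ is very general, properties \eqref{it:high} and \eqref{it:low} prevent $\alpha$ from being algebraic; see Theorem \ref{thm:obstruction}. Indeed, a cycle of class $\alpha$ would yield a class in $K_0(B)$ whose $p$-th Chern class is a prime-to-$p$ multiple of $\theta^p/p!$. This is excluded by the theorem of Engel and Schreieder, which is the one deep result that we use.

Theorem \ref{thm:main} determines all pairs $(c,p)$ for which the conjecture can fail on an abelian variety. By the Lefschetz $(1,1)$-theorem it never fails for $c=1$, and it turns out that there is no other restriction.

\begin{corollary}\label{cor:main}\leavevmode
\begin{enumerate}
\item\label{it:all_codim} Let $c\geq2$, and let $G$ be a finite abelian group of squarefree exponent. Then $G$ embeds in $Z^{2c}(X)$ for some principally polarized complex abelian variety $X$.
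\item\label{it:unramified} For every prime $p$, there is a simple complex abelian variety $A$ such that $H^3_{\mathrm{nr}}(A,\Q/\Z)$ is not $p$-divisible.
\end{enumerate}
\end{corollary}

In \S\ref{sec:prelim} we collect standard facts and state the theorem of Engel and Schreieder. The obstruction is established in \S\ref{sec:obstruction}, and the family of Theorem \ref{thm:family} is constructed in \S\ref{sec:family}. We deduce Theorem \ref{thm:main} and Corollary \ref{cor:main} in \S\ref{sec:final}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We work over the complex numbers and use Betti cohomology. For an abelian variety $A$, we identify $H^*(A,\Z)$ with the exterior algebra on $H^1(A,\Z)$, and $H^2(A,\Z)$ with the group of alternating forms on $H_1(A,\Z)$. Exterior products are written by juxtaposition. For a class $D$ of degree two we put
$$D^{[k]}:=D^k/k!.$$
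This class is integral if $D$ is. The subgroup $\Hdg^{2c}(A)\subset H^{2c}(A,\Z)$ is saturated, and therefore
\begin{equation}\label{eq:saturated}
\Hdg^{2c}(A)\otimes\Z_p=\bigl(\Hdg^{2c}(A)\otimes\Q_p\bigr)\cap H^{2c}(A,\Z_p).
\end{equation}
A point is \emph{very general} if it lies outside a suitable countable union of proper closed analytic subsets.

\subsection{Chern characters}
We write $\ch_j(\xi)\in H^{2j}(A,\Q)$ for the components of the Chern character of a class $\xi\in K_0(A)$. The next two lemmas are standard.

\begin{lemma}\label{lem:integral}
Let $A$ be an abelian variety and $\xi\in K_0(A)$. Then $\ch_j(\xi)\in\Hdg^{2j}(A)$ for all $j$.
\end{lemma}

\begin{proof}
The class $\ch_j(\xi)$ is a rational Hodge class. The topological Chern character maps $K^*(S^1)$ isomorphically onto $H^*(S^1,\Z)$. By the K\"unneth formula, the same holds for any product of circles, so $\ch_j(\xi)$ is integral.
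\end{proof}

Let $\cA\to S$ be a projective family of abelian varieties over a contractible complex manifold. We identify the cohomology groups of all its fibres $A_s$ by parallel transport.

\begin{lemma}\label{lem:specialization}
Let $s\in S$ be very general, and let $0\in S$ be any point.
\begin{enumerate}
\item\label{it:hodge} Every Hodge class on $A_s$ is a Hodge class on all fibres.
\item\label{it:sheaf} For every closed subscheme $W\subset A_s$ there is a closed subscheme $W_0\subset A_0$ with $\ch(\cO_{W_0})=\ch(\cO_W)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The locus where a given rational class is a Hodge class is closed analytic in $S$, and there are countably many classes. This proves \eqref{it:hodge}.

The relative Hilbert space of $\cA\to S$ has countably many irreducible components, each proper over $S$. Choose $s$ outside the images of those that do not map onto $S$. Then $W$ lies in a component $T$ which also contains a subscheme $W_0\subset A_0$. The structure sheaf of the universal subscheme is flat over $T$. Locally on $T$, it therefore has a finite locally free resolution that stays exact on the fibres. Hence the Chern character of the fibres is locally constant on $T$, and so it is constant.
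\end{proof}

\subsection{Minimal classes}
Let $(B,\theta)$ be a very general principally polarized abelian variety of dimension $g$. For $0\leq k\leq g$, the class $\theta^{[k]}$ is primitive and generates $\Hdg^{2k}(B)$; see \cite{Mattuck58}.

\begin{theorem}[Engel--Schreieder {\cite[Theorem 1.1]{ES}}]\label{thm:ES}
Let $(B,\theta)$ be a very general principally polarized abelian variety of dimension $g$, and let $1\leq k<g$. If $m\in\Z$ and $m\theta^{[k]}$ is the class of an algebraic cycle, then $m$ is divisible by every prime $p\leq(k+1)/2$.
\end{theorem}

The case $p=2$ is contained in \cite[Theorem 1.1]{EdGFS}.

\subsection{Divisible squares}
The following lemma is a form of Mukai's computation of Chern characters of semi-homogeneous bundles \cite{Mukai}. It is used only to bound $Z^4$ from above.

\begin{lemma}\label{lem:square}
Let $A$ be an abelian variety, $L\in\NS(A)$ and $d\geq1$. Suppose that $L\equiv ab\pmod d$ for some $a,b\in H^1(A,\Z)$. Then $L^2/d$ is algebraic.
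\end{lemma}

\begin{proof}
Let $f\colon A'\to A$ be the isogeny defined by the kernel of $a\colon H_1(A,\Z)\to\Z/d$. Its degree $d'$ divides $d$. As $f^*a$ is divisible by $d$, we have $f^*L=dM$ for an integral Hodge class $M$, which is a divisor class. Then $f_*(M^2)=d'L^2/d^2$, and so $L^2/d=(d/d')f_*(M^2)$.
\end{proof}

\section{An obstruction to algebraicity in degree four}\label{sec:obstruction}

In this section $p$ is a prime, and $(B,\theta)$ is a very general principally polarized abelian variety of dimension $g\geq2p$. By Lemma \ref{lem:integral}, for $\eta\in K_0(B)$ and $0\leq j\leq g$ we can write
$$\ch_j(\eta)=m_j(\eta)\,\theta^{[j]},\qquad m_j(\eta)\in\Z.$$
For a line bundle of class $a\theta$ we have $m_j=a^j$, so $m_1\equiv m_p\pmod p$ by Fermat's little theorem. We first extend this congruence to all of $K_0(B)$.

\begin{proposition}\label{prop:congruence}
For every $\eta\in K_0(B)$ we have $m_1(\eta)\equiv m_p(\eta)\pmod p$.
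\end{proposition}

\begin{proof}
Write $m_j=m_j(\eta)$. By Newton's identities, the total Chern class of $\eta$ is
$$c(\eta)=\exp\Bigl(\sum_{j\geq1}(-1)^{j-1}(j-1)!\,\ch_j(\eta)\Bigr)=\exp\Bigl(\sum_{j\geq1}(-1)^{j-1}\frac{m_j}{j}\,\theta^j\Bigr).$$
Thus $c_p(\eta)=\mu\,\theta^{[p]}$, where the integer $\mu$ is given by
$$\mu=p!\sum_{k_1+2k_2+\dots+pk_p=p}\ \prod_{j=1}^p\frac{1}{k_j!}\Bigl(\frac{(-1)^{j-1}m_j}{j}\Bigr)^{k_j}.$$
Each product in this sum lies in $\Z_{(p)}$, except possibly the one with $k_1=p$ and the one with $k_p=1$. By the theorems of Fermat and Wilson,
\begin{equation}\label{eq:mu}
\mu\equiv m_1^p+(-1)^{p-1}(p-1)!\,m_p\equiv m_1-m_p\pmod p.
\end{equation}
On the other hand, Chern classes are algebraic, and hence so is
$$c_p(\eta)\cdot\theta^{p-1}=\mu\,(p+1)(p+2)\cdots(2p-1)\,\theta^{[2p-1]}.$$
Theorem \ref{thm:ES} applies with $k=2p-1<g$ and shows that $p\mid\mu$. Together with \eqref{eq:mu}, this proves the proposition.
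\end{proof}

\begin{remark}
The hypothesis on $B$ cannot be dropped. On a Jacobian, the Picard bundles of Mattuck \cite{Mattuck61} and their duals give classes with total Chern class $e^\theta$, that is, with $m_1=1$ and $m_j=0$ for $j\geq2$. The proof above reverses this classical way of producing the minimal classes.
\end{remark}

\begin{theorem}\label{thm:obstruction}
Let $\cA\to S$ be a projective family of abelian varieties over a contractible complex manifold. Let $A$ be a very general fibre and let $0\in S$. Let $E$ be an elliptic curve, $\pi\colon E\times B\to B$ the projection, and $\iota\colon E\times B\to A_0$ a morphism. Assume that
\begin{equation}\label{eq:hypothesis}
\pi_*\iota^*\gamma\equiv0\pmod p\qquad\text{for all }\gamma\in\Hdg^{2p+2}(A).
\end{equation}
Then $\pi_*\iota^*a\equiv0\pmod p$ for every algebraic class $a\in H^4(A,\Z)$.
\end{theorem}

\begin{proof}
By linearity we may assume that $a$ is the class of a subvariety $W\subset A$ of codimension two. Then $\ch_2(\cO_W)=a$. By Lemma \ref{lem:integral},
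$$\gamma:=\ch_{p+1}(\cO_W)\in\Hdg^{2p+2}(A).$$
Lemma \ref{lem:specialization} gives a subscheme $W_0\subset A_0$ with $\ch(\cO_{W_0})=\ch(\cO_W)$. Consider
$$\eta:=R\pi_*L\iota^*[\cO_{W_0}]\in K_0(B).$$
The relative tangent bundle of $\pi$ is trivial, so the Grothendieck--Riemann--Roch theorem gives
$$\ch_j(\eta)=\pi_*\iota^*\ch_{j+1}(\cO_{W_0})\qquad\text{for all }j\geq0.$$
In particular,
$$m_1(\eta)\,\theta=\pi_*\iota^*a,\qquad m_p(\eta)\,\theta^{[p]}=\pi_*\iota^*\gamma.$$
Since $\theta^{[p]}$ is primitive, \eqref{eq:hypothesis} implies that $p\mid m_p(\eta)$. By Proposition \ref{prop:congruence}, we get $p\mid m_1(\eta)$, as required.
\end{proof}

\section{A family of abelian varieties of Picard number two}\label{sec:family}

We now construct the family of Theorem \ref{thm:family}. Its very general fibre has two divisor classes whose supports are complementary over $\Q_p$ but overlap modulo $p$. The overlap is large enough to make their product divisible by $p$, and small enough to limit the denominators of Hodge classes of higher degree.

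\begin{proof}[Proof of Theorem \ref{thm:family}]
We treat the two kinds of examples together.
\begin{itemize}
\item For kind \ref{it:simple}, let $F$ be a real quadratic field in which all primes $p\mid n$ split, for instance $\Q(\sqrt{\ell})$ for a prime $\ell\equiv1\pmod{8n}$. Put $F'=F$.
\item For kind \ref{it:split}, let $F=\Q\times\Q$, and let $F'$ be the ideal $0\times\Q$.
\end{itemize}
For each prime $p\mid n$ we fix an isomorphism $F\otimes\Q_p\cong\Q_p\times\Q_p$, taking the obvious one in the second case.

\begin{step}[The special fibre]\label{step:lattice}
By weak approximation there is a totally positive $\kappa\in F^\times$ whose image in $\Q_p^\times\times\Q_p^\times$ equals $(p,-1)$ up to squares, for every $p\mid n$. Consider the $F$-valued quadratic forms
$$Q(m_1,m_2)=m_1^2+\kappa m_2^2\ \text{ on }F^2,\qquad Q'(m)=nm^2\ \text{ on }F'.$$
Let $\beta$ and $\beta'$ be the symmetric $F$-bilinear forms with $\beta(m,m)=Q(m)$ and $\beta'(m,m)=Q'(m)$.

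Let $p\mid n$. The space $F^2\otimes\Q_p$ is the direct sum of two planes, one for each factor of $F\otimes\Q_p$. By the choice of $\kappa$, there are coordinates $x,z$ on the first plane and $u,y$ on the second such that
\begin{equation}\label{eq:Q}
Q=\bigl(x^2+pz^2,\ 2uy\bigr).
\end{equation}
Define a linear form $w$ by
\begin{equation}\label{eq:w}
u=x+pw.
\end{equation}
Then $x,y,z,w$ are coordinates on $F^2\otimes\Q_p$. Let $\Lambda_p$ be the lattice on which all four take values in $\Z_p$. Choose a $\Z$-lattice $\Lambda\subset F^2$ with $\Lambda\otimes\Z_p=\Lambda_p$ for all $p\mid n$.

Let $\Lambda'$ be the ring of integers of $F'$. The two projections $F\otimes\Q_p\to\Q_p$ give coordinates $s,t$ on $\Lambda'\otimes\Z_p$, and
\begin{equation}\label{eq:Q'}
Q'=(ns^2,\ nt^2).
\end{equation}
For kind \ref{it:split} there is only the coordinate $t$, and all terms involving $s$ below are to be read as zero. We set
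$$A_0:=(E\otimes_\Z\Lambda)\times(B\otimes_\Z\Lambda').$$
This is isomorphic to $E^4\times B^2$ for kind \ref{it:simple}, and to $E^4\times B$ for kind \ref{it:split}.

By the Chinese remainder theorem, there are $v\in\Lambda$ and $v'\in\Lambda'$ such that, for all $p\mid n$,
\begin{equation}\label{eq:v}
(x,y,z,w)(v)\equiv(1,0,0,0),\qquad(s,t)(v')\equiv(0,1)\pmod p.
\end{equation}
We define $\iota\colon E\times B\to A_0$ by $\iota(e,b)=(e\otimes v,\,b\otimes v')$.
\end{step}

\begin{step}[The family, and property \eqref{it:fibre}]\label{step:family}
Put $H=H_1(A_0,\Z)$, and let $\varepsilon\in H^2(E,\Z)$ be the class of a point. The $F$-module
$$H_\Q=\bigl(H_1(E,\Q)\otimes F^2\bigr)\oplus\bigl(H_1(B,\Q)\otimes F'\bigr)$$
carries the alternating $F$-bilinear form
$$\psi:=(\varepsilon\otimes\beta)\oplus(\theta\otimes\beta').$$
The isomorphism $F\otimes\R\cong\R\times\R$ gives a decomposition $H_\R=V_1\oplus V_2$, and the two components $\psi_1,\psi_2$ of $\psi$ are symplectic forms on $V_1,V_2$. Since $\kappa$ is totally positive, a positive multiple of $\Tr_{F/\Q}\circ\,\psi=\psi_1+\psi_2$ is a polarization of $A_0$.

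Let $S$ be the set of $F$-linear complex structures $J$ on $H_\R$ for which this form is a polarization. It is the product of the Siegel spaces of $(V_1,\psi_1)$ and $(V_2,\psi_2)$, hence a contractible complex manifold. The tori $H_\R/H$ with these complex structures form a family $\cA\to S$ that contains $A_0$. The family is projective, as it is pulled back from a fine moduli space of polarized abelian varieties with level structure.

Let $\mathfrak g=\mathfrak{sp}(V_1,\psi_1)\times\mathfrak{sp}(V_2,\psi_2)$. Every $J\in S$ is an element of $\mathfrak g$ with both components non-zero. The linear span of $S$ in $\mathfrak g$ is stable under conjugation by $\Sp(V_1)\times\Sp(V_2)$, so it is an ideal. Both factors of $\mathfrak g$ are simple, so $S$ spans $\mathfrak g$.

Let $A$ be a very general fibre. A rational class of even degree is a Hodge class for $J$ if and only if it is killed by $J$, acting as a derivation. By Lemma \ref{lem:specialization}, the rational Hodge classes on $A$ are therefore the $\mathfrak g$-invariant ones. By the invariant theory of the symplectic group, the $\mathfrak g$-invariants of $\bigwedge^*H_\R^\vee$ are the polynomials in $\psi_1$ and $\psi_2$. Hence
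\begin{equation}\label{eq:NS}
\NS(A)\otimes\Q=\{\lambda\circ\psi\mid\lambda\in\Hom_\Q(F,\Q)\},
\end{equation}
and this two-dimensional space generates the algebra of rational Hodge classes on $A$.

In the same way, an endomorphism of $A$ commutes with all $J\in S$, hence with $\mathfrak g$. The commutant of $\mathfrak g$ in $\End(H_\R)$ is $F\otimes\R$, so $\End(A)\otimes\Q=F$. If $F$ is a field, then $A$ is simple of dimension $2g+4$. If $F=\Q\times\Q$, then $V_1$ and $V_2$ are defined over $\Q$, of dimensions $4$ and $2g+4$. Their complex structures vary independently over the full Siegel spaces, so $A$ is of kind \ref{it:split}. This proves \eqref{it:fibre}.
\end{step}

\begin{step}[Computation of $\pi_*\iota^*$ modulo $p$]\label{step:restriction}
Fix a prime $p\mid n$ and a basis $e_1,e_2$ of $H^1(E,\Z)$ with $\varepsilon=e_1e_2$. Put $x_i=e_i\otimes x$, and define $y_i,z_i,w_i$ likewise. Then $H^1(A_0,\Z_p)$ is the direct sum of the free module with basis
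$$x_1,\ x_2,\ y_1,\ y_2,\ z_1,\ z_2,\ w_1,\ w_2$$
and the two modules $H^1(B,\Z_p)\otimes s$ and $H^1(B,\Z_p)\otimes t$. Let $\theta_s$ and $\theta_t$ be the classes induced by $\theta$ on these last two summands. A symplectic basis of $H^1(B,\Z)$ gives bases of both summands, and an expression
$$\theta_t=\tau_1+\dots+\tau_g,$$
where the $\tau_k$ are products of disjoint pairs of basis vectors. The monomials in all these basis vectors form a $\Z_p$-basis of $H^*(A_0,\Z_p)$.

By \eqref{eq:Q}, \eqref{eq:w} and \eqref{eq:Q'}, the two components of $\psi$ over $\Q_p$ are
\begin{equation}\label{eq:D}
\begin{aligned}
D&=x_1x_2+p\,z_1z_2+n\theta_s,\\
D'&=(x_1+pw_1)\,y_2+y_1\,(x_2+pw_2)+n\theta_t.
\end{aligned}
\end{equation}
By \eqref{eq:NS} they form a basis of $\NS(A)\otimes\Q_p$, and by \eqref{eq:saturated} they lie in $\NS(A)\otimes\Z_p$. By Step \ref{step:family}, any $\gamma\in\Hdg^{2j+2}(A)\otimes\Z_p$ can be written as
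\begin{equation}\label{eq:gamma}
\gamma=\sum_{i=0}^{j+1}b_i\,D^{[i]}\,D'^{\,[j+1-i]},\qquad b_i\in\Q_p.
\end{equation}

Let $r\colon H^*(A_0,\Z_p)\to H^*(E\times B,\Z_p)$ be the homomorphism of $\Z_p$-algebras defined on $H^1$ as follows. It sends $x_i$ to $e_i$, it identifies $H^1(B,\Z_p)\otimes t$ with $H^1(B,\Z_p)$, and it kills all other basis vectors. By \eqref{eq:v}, we have $\iota^*\equiv r\pmod p$ on $H^1$, and hence in all degrees. Since $r(D)=\varepsilon$ and $r(D')=n\theta$,
$$r(\gamma)=b_0\,n^{j+1}\theta^{[j+1]}+b_1\,n^j\,\varepsilon\,\theta^{[j]}.$$
The first term is killed by $\pi_*$, and therefore
\begin{equation}\label{eq:pushforward}
\pi_*\iota^*\gamma\equiv\pi_*r(\gamma)=b_1n^j\,\theta^{[j]}\pmod p.
\end{equation}
\end{step}

\begin{step}[Property \eqref{it:high}]
Take $j=p$ in \eqref{eq:gamma}. We compute the coefficient in $\gamma$ of the monomial
$$\omega=(z_1z_2)(x_1y_2)(y_1x_2)\,\tau_1\cdots\tau_{p-2},$$
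which has degree $2p+2$. For this we may set $w_1=w_2=0$ and $\theta_s=0$, so that
$$D=x_1x_2+p\,z_1z_2,\qquad D'=x_1y_2+y_1x_2+n(\tau_1+\dots+\tau_g).$$
The term of \eqref{eq:gamma} with $i=0$ does not involve $z_1z_2$, and the terms with $i\geq3$ vanish. The term with $i=2$ is a multiple of $x_1x_2z_1z_2\,D'^{\,[p-1]}$. It does not involve $y_1$ or $y_2$, because $x_1x_2$ annihilates both $x_1y_2$ and $y_1x_2$. So only $i=1$ contributes.

The summands of $D'$ commute and have square zero, so $D'^{\,[p]}$ is their $p$-th elementary symmetric function. Hence the coefficient of $\omega$ in $\gamma$ is $b_1\,p\,n^{p-2}$. It lies in $\Z_p$, since $\gamma$ is integral. It follows that
$$b_1n^p\in\frac{n^2}{p}\,\Z_p=p\,\Z_p,$$
and \eqref{eq:pushforward} gives \eqref{it:high}.
\end{step}

\begin{step}[Property \eqref{it:low}]\label{step:alpha}
By \eqref{eq:D},
$$D\cdot D'\equiv x_1x_2\,(x_1y_2+y_1x_2)=0\pmod p.$$
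Since $n$ is squarefree, $D\cdot D'/n$ lies in $\Hdg^4(A)\otimes\Z_p$. The classes $D$ and $D'$ depend on $p$. By the Chinese remainder theorem, we can choose $L,L'\in\NS(A)$ such that
\begin{equation}\label{eq:L}
L-D,\ L'-D'\ \in\ p^2\NS(A)\otimes\Z_p\qquad\text{for all }p\mid n.
\end{equation}
Then $L\cdot L'$ is divisible by every $p\mid n$. Thus $\alpha=L\cdot L'/n$ is integral, and $\alpha\equiv D\cdot D'/n\pmod p$. Formula \eqref{eq:pushforward}, with $j=1$ and $b_1=1/n$, gives $\pi_*\iota^*\alpha\equiv\theta\pmod p$. As this holds for all $p\mid n$, we obtain \eqref{it:low}.
\end{step}
The proof of Theorem \ref{thm:family} is complete.
\end{proof}

\begin{remark}\label{rem:special}
The class $\alpha$ is algebraic on $A_0$. Indeed, for $p\mid n$ we have
$$\frac{D\cdot D'}{p}=x_1x_2\Bigl(w_1y_2+y_1w_2+\frac np\,\theta_t\Bigr)+\Bigl(z_1z_2+\frac np\,\theta_s\Bigr)D',$$
and all four factors on the right lie in $\NS(A_0)\otimes\Z_p$. By \eqref{eq:L}, the image of $\alpha$ in $Z^4(A_0)\otimes\Z_p$ vanishes. Since $n\alpha$ is algebraic, so is $\alpha$.
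\end{remark}

\section{Main results}\label{sec:final}

\subsection{A Hodge class of order $n$}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $(B,\theta)$ be a very general principally polarized abelian variety of dimension $g$, and let $E$ be any elliptic curve. Let $A$, $L$, $L'$ and $\alpha$ be as in the proof of Theorem \ref{thm:family}, with $A$ of the desired kind. The class $n\alpha=L\cdot L'$ is algebraic.

Suppose that $m\alpha$ is algebraic, and let $p\mid n$. By property \eqref{it:high}, Theorem \ref{thm:obstruction} applies at $p$. Combined with property \eqref{it:low}, it gives
$$m\theta\equiv\pi_*\iota^*(m\alpha)\equiv0\pmod p.$$
Hence $p\mid m$. As $n$ is squarefree, $\alpha$ has order exactly $n$ in $Z^4(A)$.

It remains to compute $Z^4(A)\otimes\Z_p$ for an odd prime $p\mid n$. Let
$$\gamma=b_0\,D'^{\,[2]}+b_1\,D\cdot D'+b_2\,D^{[2]}\in\Hdg^4(A)\otimes\Z_p.$$
By \eqref{eq:D}, the coefficients in $\gamma$ of the monomials
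$$x_1y_2y_1x_2,\qquad x_1x_2\tau_1,\qquad x_1x_2z_1z_2$$
are $b_0$, $nb_1$ and $pb_2$, respectively. These lie in $\Z_p$. Conversely, the classes $D'^{\,2}$, $D\cdot D'/n$ and $D^2/p$ are integral. So they generate $\Hdg^4(A)\otimes\Z_p$. By \eqref{eq:L} and Nakayama's lemma, the classes $L'^{\,2}$, $\alpha$ and $L^2/p$ generate it as well. The first of these is algebraic. The last is algebraic by Lemma \ref{lem:square}, because $L\equiv x_1x_2\pmod p$. Therefore $Z^4(A)\otimes\Z_p$ is generated by $\alpha$, and it is isomorphic to $\Z/p$.
\end{proof}

The next statement shows that a single divisor class cannot produce such examples. It applies to a very general polarized abelian variety of any type.

\begin{proposition}\label{prop:rank_one}
Let $A$ be an abelian variety of dimension at least two. Suppose that $\Hdg^4(A)\otimes\Q$ is spanned by the square of a polarization $L$. Then $Z^4(A)$ has order at most two.
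\end{proposition}

\begin{proof}
We may assume that $L$ is primitive. In a suitable basis of $H^1(A,\Z)$ we then have $L=\sum_id_ia_ib_i$, with $1=d_1\mid d_2\mid\cdots$. The class
$$\frac{L^2}{2d_2}=\sum_{i<j}\frac{d_id_j}{d_2}\,a_ib_ia_jb_j$$
is integral and primitive, so it generates $\Hdg^4(A)$. Since $L\equiv a_1b_1\pmod{d_2}$, twice this class is algebraic by Lemma \ref{lem:square}.
\end{proof}

\subsection{Higher codimension and unramified cohomology}

\begin{proof}[Proof of Corollary \ref{cor:main}]
We begin with \eqref{it:all_codim}. We may assume that $G$ is non-trivial, and write $G=\bigoplus_i\Z/n_i$ with $n_i>1$ squarefree. By Theorem \ref{thm:main}, there are abelian varieties $A_i$ with $\Z/n_i\subset Z^4(A_i)$. Put $A=\prod_iA_i$ and $X_1=(A\times A^\vee)^4$. By Zarhin's trick \cite[Remark 16.12]{Milne}, $X_1$ admits a principal polarization. Pullback from the factors $A_i$ defines a homomorphism
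$$\bigoplus_iZ^4(A_i)\longrightarrow Z^4(X_1),$$
and restriction to these factors is a left inverse. So $G$ embeds in $Z^4(X_1)$.

Now let $Y$ be a principally polarized abelian variety of dimension $c-2$, and put $X=X_1\times Y$. Pushforward along $X_1\times\{0\}\hookrightarrow X$ gives a homomorphism $Z^4(X_1)\to Z^{2c}(X)$. Pushforward along the projection to $X_1$ is a left inverse. This proves \eqref{it:all_codim}.

For \eqref{it:unramified}, recall from Colliot-Th\'el\`ene and Voisin \cite[Th\'eor\`eme 3.7]{CTV} that for every smooth projective complex variety $X$ there is an exact sequence
$$0\longrightarrow H^3_{\mathrm{nr}}(X,\Z)\otimes\Q/\Z\longrightarrow H^3_{\mathrm{nr}}(X,\Q/\Z)\longrightarrow Z^4(X)_{\mathrm{tors}}\longrightarrow0.$$
Take for $X$ the simple abelian variety of Theorem \ref{thm:main} with $n=p$. Then $Z^4(X)_{\mathrm{tors}}$ is a finite group of order divisible by $p$. It is not $p$-divisible, and so neither is $H^3_{\mathrm{nr}}(X,\Q/\Z)$.
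\end{proof}

\begin{remark}
Our method has two limitations. Proposition \ref{prop:congruence} is a congruence modulo $p$ only, so we do not obtain elements of order $p^2$. Also, the dimension of our examples grows with $p$, so they do not settle the problem on fourfolds posed in \cite[Problem 32]{Report}. In the other direction, Theorem \ref{thm:main} does show that the defect can grow quickly with the dimension. For every $d\geq8$, it gives an abelian variety of dimension $d$ whose group $Z^4$ has an element of order
$$\prod_{p\leq(d-4)/2}p=e^{(1/2+o(1))d}.$$
\end{remark}

\end{document}
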